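\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Bo}{\mathbf{B}}
\newcommand{\Ma}[1]{\mathbf{M}_{#1}}
\newcommand{\La}{\mathrm{L}}
\newcommand{\Ra}{\mathrm{R}}
\newcommand{\Co}{\mathrm{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
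\theoremstyle{remark}
\newtheorem{Question}[Theorem]{Open question}
\numberwithin{equation}{section}

\title{Gelfand--Naimark and Sakai theorems\\ for approximate $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\eps$-$C^*$ algebra obeys the axioms of a unital $C^*$ algebra, associativity included, only with accuracy $\eps$. Kitaev showed that a finite-dimensional algebra of this kind is $O(\eps)$-isomorphic to a $C^*$ algebra. We treat algebras of arbitrary dimension. First, every $\eps$-$C^*$ algebra has an $O(\eps)$-inclusion into the operators on a Hilbert space. Second, if the algebra is a dual Banach space and the axioms also hold for matrices over it, then it is $O(\eps)$-isomorphic to a von Neumann algebra at all matrix levels. No amenability, separability, or weak$^*$ continuity is assumed, and the constants are universal. The hypothesis about matrices can be dropped for atomic, commutative, and properly infinite algebras; the atomic case contains Kitaev's theorem. Whether it can always be dropped remains open.
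\end{abstract}

\tableofcontents

\paragraph*{Notation.} Involutions are written with a dagger and dual spaces with a star. The operators of left and right multiplication by $X$ are $\La_X$ and $\Ra_X$. We write $\Ma{k,l}(\A)$ for the $k\times l$ matrices over $\A$, $e_{ij}$ for the scalar matrix units, and $X^{(m)}$ for the block-diagonal matrix made of $m$ copies of $X$. Accuracy parameters are positive and less than suitable universal constants, and the constants in $O(\cdot)$ are universal. The symbol $o(1)$ stands for a function of $\eps$ that tends to zero with $\eps$. It may depend on numbers that have been declared fixed, but never on the algebra or on matrix sizes. Finally, $\approx$ means equality up to $o(1)$, times the norms of the variables in which the expression is linear.

\section{Motivation: What remains true for infinite systems?}

Suppose that an encoded quantum system is known only through a recovery operation, described by an almost idempotent unital completely positive map $\Phi$ on $\Bo(\Hi)$. The observables nearly preserved by $\Phi$ can be multiplied by a rule close to $\Phi(XY)$, but this multiplication is only approximately associative. Kitaev~\cite{Kit} called the resulting structure an $\eps$-$C^*$ algebra and constructed it for every Hilbert space $\Hi$. His main theorem says that a \emph{finite-dimensional} $\eps$-$C^*$ algebra is $O(\eps)$-isomorphic to a $C^*$ algebra \cite[Theorem~2.3]{Kit}. It has a variant with matrix norms \cite[Theorem~10.5]{Kit}, which is the one applied to quantum channels. Ranard, Walter, and Witteveen~\cite{RWW} have since used Kitaev's theorem to round approximate quantum cellular automata.

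As the bounds do not involve the dimension, one expects infinite-dimensional counterparts. Two classical results suggest their form. By the Gelfand--Naimark theorem, every $C^*$ algebra is an algebra of operators. By Sakai's theorem~\cite{Sak}, a $C^*$ algebra that is a dual Banach space is a von Neumann algebra. Approximate versions of these statements do not follow from~\cite{Kit} by taking a limit, because a general algebra is not exhausted by finite-dimensional ones. The proof in~\cite{Kit} does not carry over either: it finds projections by the Lefschetz--Hopf theorem on a compact manifold and then builds the isomorphism in finitely many steps.

There is a large theory of perturbations of a \emph{given} algebra. Johnson~\cite{Joh77} and Raeburn and Taylor~\cite{RT} derived the rigidity of multiplication from the vanishing of Hochschild cohomology. For von Neumann algebras, the completely bounded cohomology vanishes by the work of Christensen and Sinclair (see~\cite{CES,CS,SS}), and Ricard and Roydor~\cite{RR} proved stability in the completely bounded Banach--Mazur distance. The vanishing of bounded cohomology is the subject of the recent preprint~\cite{OAI}. All these results start from an exactly associative algebra. Our task is to produce one.

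\section{Main theorems and the proof strategy}

We follow the definitions of~\cite{Kit}.

\begin{Definition}
An \emph{$\eps$-$C^*$ algebra} is a complex Banach space $\A$ with a bilinear multiplication, a conjugate linear isometric involution, and an element $I=I^\dag$ such that $(XY)^\dag=Y^\dag X^\dag$ and
\begin{gather}
\label{ax1}
\|XY\|\le(1+\eps)\|X\|\|Y\|,\qquad \|(XY)Z-X(YZ)\|\le\eps\|X\|\|Y\|\|Z\|,\\
\label{ax2}
\|IX-X\|\le\eps\|X\|,\qquad \|XI-X\|\le\eps\|X\|,\qquad \bigl|\|I\|-1\bigr|\le\eps,\\
\label{ax3}
\|X^\dag X\|\ge(1-\eps)\|X\|^2.
\end{gather}
It is \emph{extended} if $\A$ is an operator space and every $\Ma{n}(\A)$ is an $\eps$-$C^*$ algebra. Here an operator space has norms on all matrix spaces, with $\|\alpha X\beta\|\le\|\alpha\|\|X\|\|\beta\|$ for scalar matrices $\alpha,\beta$ and $\|X\oplus Y\|=\max\{\|X\|,\|Y\|\}$.
\end{Definition}

\begin{Definition}
A \emph{$\delta$-homomorphism} is a bounded linear map $v$ that commutes with the involution and satisfies $\|v(XY)-v(X)v(Y)\|\le\delta\|X\|\|Y\|$ and $\|v(I)-I\|\le\delta$. The word \emph{non-unital} waives the last condition. A \emph{$\delta$-inclusion} also satisfies $\bigl|\|v(X)\|-\|X\|\bigr|\le\delta\|X\|$, and a \emph{$\delta$-isomorphism} is in addition bijective. Such maps are \emph{extended} if the conditions hold for matrices of all sizes.
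\end{Definition}

\begin{Theorem}\label{th_GN}
Every $\eps$-$C^*$ algebra $\A$ has an $O(\eps)$-inclusion $\pi\colon\A\to\Bo(\Hi)$ for some Hilbert space $\Hi$. If associativity holds with accuracy $\eta\le\eps$, then one can have $\|\pi(XY)-\pi(X)\pi(Y)\|\le O(\eta)\|X\|\|Y\|$.
\end{Theorem}

\begin{Theorem}\label{th_ext}
Let $\A$ be an extended $\eps$-$C^*$ algebra. Then $\A^{**}$, with the Arens product, has an extended $O(\eps)$-isomorphism onto a von Neumann algebra. If $\A$ is a dual Banach space, then so does $\A$ itself.
\end{Theorem}

The third theorem needs some terminology. A \emph{$\delta$-projection} is a Hermitian $P$ with $\|P^2-P\|\le\delta$. For two such elements, the map $X\mapsto PXQ$ is close to an idempotent $\Co_{P,Q}$, whose image is denoted by $\Su_{P,Q}$, or by $\Su_P$ if $Q=P$. The projection $P$ is \emph{one-dimensional} if $\dim\Su_P=1$. We call an $\eps$-$C^*$ algebra
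\begin{itemize}
\item \emph{atomic} if for each $X$ there is a one-dimensional $c_0\eps$-projection $Q$ with $\|XQ\|\ge\|X\|/2$, where $c_0$ is the constant in (K2) below;
\item \emph{$\eps$-commutative} if $\|XY-YX\|\le\eps\|X\|\|Y\|$ for all $X,Y$;
\item \emph{properly infinite} if it contains $S_1,S_2$ with $\|S_i^\dag S_j-\delta_{ij}I\|\le1/4$.
\end{itemize}

\begin{Theorem}\label{th_plain}
Let $\A$ be an $\eps$-$C^*$ algebra and a dual Banach space. If $\A$ is atomic, $\eps$-commutative, or properly infinite, then it is $O(\eps)$-isomorphic to a von Neumann algebra. Every finite-dimensional $\eps$-$C^*$ algebra is atomic.
\end{Theorem}

Thus, Theorems~\ref{th_plain} and~\ref{th_ext} contain Theorems~2.3 and~10.5 of~\cite{Kit}, neither of which is used here. The linear rate is optimal, since a $\delta$-inclusion into $\Bo(\Hi)$ forces associativity with accuracy $O(\delta)$. The admissible range of $\eps$ is universal but comes from compactness arguments, so we do not compute it. We have not been able to prove or disprove the statement that would unify these results.

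\begin{Question}
Is every $\eps$-$C^*$ algebra that is a dual Banach space $O(\eps)$-isomorphic to a von Neumann algebra? The main case left open is that of algebras resembling $\mathrm{II}_1$ factors, given without matrix norms.
\end{Question}

Let us outline the proofs. The associativity defect $h(X,Y,Z)=(XY)Z-X(YZ)$ is a 3-cocycle, and it can be reduced if it is nearly a coboundary. This approach is discussed in \cite[Section~2]{Kit} and set aside because no suitable analogue of the Haar measure was available. We replace the Haar measure with averages $\ph\mapsto\sum_s\ph(\,\cdot\,a_s)a_s^\dag$, where $\sum_sa_sa_s^\dag$ is close to $I$. Christensen and Sinclair~\cite{CS} used such averages to turn completely bounded maps on a von Neumann algebra into module maps. In our setting, each averaging costs an error of order $\eps$, while the number of conditions to be met is unbounded. We arrange the inductions so that an error $a$ can always be improved to $O(a^2)$ plus a small constant. The general scheme of alternating extension with error reduction is borrowed from~\cite{Kit}. This gives Theorem~\ref{th_ext} in Sections~\ref{sec_fold}--\ref{sec_ext}.

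For Theorem~\ref{th_GN}, we look for a one-dimensional projection $Q$ in a larger algebra $\B$ and let $\A$ act on $\B Q$. Projections are obtained without topology, from approximate representations of the group $\mathbb{Z}$. By splitting them repeatedly, we arrive either at a commutative corner or at a corner that has arbitrarily many orthogonal copies. The latter acquires matrix norms, so Theorem~\ref{th_ext} applies to it. This occupies Sections~\ref{sec_mat}--\ref{sec_GN}. Theorem~\ref{th_plain} is deduced in Section~\ref{sec_plain}.

\section{Some analytic tools}

\subsection{Known facts and passage to the limit}

We use the following facts from~\cite{Kit}. The approximate algebras in them may have any dimension.
\begin{itemize}
\item[(K1)] (Propositions 8.1 and 10.3.) A non-unital $\delta$-homomorphism $v$ of $\eps$-$C^*$ algebras has norm at most $1+O(\delta+\eps)$. If $\|v(X)\|\ge\gamma\|X\|$ for all $X$ and some $\gamma>2\delta$, then this bound holds with $\gamma=1-O(\delta+\eps)$. For an extended $\delta$-homomorphism, it then holds at all matrix levels.
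\item[(K2)] (Lemma 8.2.) A non-unital $\delta$-homomorphism from a finite-dimensional $C^*$ algebra to an $\eps$-$C^*$ algebra is $O(\delta+\eps)$-close to a non-unital $c_0\eps$-homomorphism, where $c_0$ is universal. (To reduce this to the unital case, adjoin a summand $\CC$ and map it to $I-v(I)$.) In particular, a $\delta$-projection is $O(\delta+\eps)$-close to a $c_0\eps$-projection.
\item[(K3)] (Proposition 3.1 and Section 7.) An operator $T$ with $\|T\|\le2$ and $\|T^2-T\|\le\delta$ is $O(\delta)$-close to an idempotent given by a fixed series of polynomials in $T$. Taking $T=\frac12(\La_P\Ra_Q+\Ra_Q\La_P)$ defines $\Co_{P,Q}$. If $P$ is a nonvanishing $\delta$-projection, then $\Su_P$ with the product $\Co_{P,P}(XY)$ is an $O(\delta+\eps)$-$C^*$ algebra.
\end{itemize}
Here \emph{nonvanishing} means $\|P\|\ge1/2$. We often use the elementary dichotomy that an element with $\|P^2-P\|\le\delta$ is either nonvanishing or of norm $O(\delta)$.

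An ultraproduct of $\eps_j$-$C^*$ algebras with $\eps_j\to0$ is a unital $C^*$ algebra. Consider a statement about a fixed number of elements of bounded norm, saying that some non-strict norm inequalities imply others, which may involve new elements whose existence is asserted. If the statement is true in all $C^*$ algebras, then its conclusion holds up to $o(1)$ in $\eps$-$C^*$ algebras, even when its hypotheses hold only up to $o(1)$. Indeed, a sequence of counterexamples would give a counterexample in the ultraproduct. We refer to this as \emph{transfer}. For instance, if $f$ is a fixed continuous function and $H$ is Hermitian of bounded norm, polynomial approximation defines $f(H)$ so that the rules of function calculus hold up to $o(1)$. Brackets in products of boundedly many factors are omitted when they are immaterial.

\subsection{Enlargements}

The first Arens product on a bidual is $XY=\lim_\mu\lim_\nu X_\mu Y_\nu$, where $X_\mu\to X$ and $Y_\nu\to Y$ are bounded nets in the original algebra and all limits are weak$^*$. It is weak$^*$ continuous in $X$, and also in $Y$ when $X$ belongs to the original algebra.

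The \emph{enlargements} of an $\eps$-$C^*$ algebra $\A$ form the smallest class that contains $\A$ and is closed under three operations: ultraproducts, biduals with the first Arens product, and completed unions of increasing sequences. Each enlargement contains $\A$ and has an isometric involution. A finite-dimensional algebra is its own only enlargement.

\begin{Lemma}\label{lem_enl}
An enlargement $\B$ satisfies each inequality in \eqref{ax1} and \eqref{ax2} with the same constant as $\A$, and $(XY)^\dag=Y^\dag X^\dag$ for $X\in\A$, $Y\in\B$. The symmetrized product $\frac12\bigl(XY+(Y^\dag X^\dag)^\dag\bigr)$ differs from $XY$ by $o(1)\|X\|\|Y\|$ and makes $\B$ into an $o(1)$-$C^*$ algebra.
\end{Lemma}

\begin{proof}
Axiom \eqref{ax3} gives $\|I+iH\|\le1+\|H\|^2+O(\eps)$ for Hermitian $H\in\A$ with $\|H\|\le1$. This inequality and the properties in the first sentence of the lemma survive all three operations with unchanged constants. For biduals, this follows from Goldstine's theorem and the weak$^*$ lower semicontinuity of the norm.

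Now take an ultraproduct of enlargements of $\eps_j$-$C^*$ algebras with $\eps_j\to0$. It is a unital Banach algebra in which $H=H^\dag$ implies $\|I+itH\|\le1+t^2\|H\|^2$ for small real $t$. So such elements have real numerical range. The Vidav--Palmer theorem \cite[\S38]{BD} says that a unital Banach algebra spanned by elements with real numerical range is a $C^*$ algebra, whose involution fixes those elements. Hence the ultraproduct is a $C^*$ algebra with involution $\dag$, and the remaining assertions follow.
\end{proof}

\subsection{Retractions and preduals}

Let $v\colon\A\to\B$ be an $o(1)$-inclusion of $o(1)$-$C^*$ algebras. A \emph{retraction} is a linear map $\Gamma\colon\B\to\A$ with $\Gamma v=1$ and $\|\Gamma\|\le1+o(1)$. By Tomiyama's theorem~\cite{Tom}, a norm one projection onto a $C^*$ subalgebra is a bimodule map. Applying it in an ultraproduct, we get
\begin{equation}\label{tomiyama}
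\Gamma(v(X)Y)\approx X\,\Gamma(Y),\qquad \Gamma(Yv(X))\approx\Gamma(Y)\,X.
\end{equation}

Call $\A$ \emph{almost dual} if its norm is within a factor $1+O(\eps)$ of a dual Banach norm. Then the weak$^*$ limit along an ultrafilter is a retraction of the corresponding ultrapower onto $\A$. So for bounded nets and limits along an ultrafilter,
\begin{equation}\label{almost_cont}
\lim_\mu YX_\mu\approx Y\lim_\mu X_\mu,\qquad \lim_\mu X_\mu Y\approx\bigl(\lim_\mu X_\mu\bigr)Y.
\end{equation}
The canonical projection $\Gamma\colon\A^{**}\to\A$ is a weak$^*$ continuous retraction. If $X_\mu\in\A$ converge boundedly to $X\in\A^{**}$, then \eqref{tomiyama} gives
\begin{equation}\label{Gamma_mult}
\Gamma(XY)=\lim_\mu\Gamma(X_\mu Y)\approx\lim_\mu X_\mu\Gamma(Y)=\Gamma(X\,\Gamma(Y))\approx\Gamma(X)\Gamma(Y).
\end{equation}
The next lemma adapts the proof of Sakai's theorem that is based on Tomiyama's theorem.

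\begin{Lemma}\label{lem_quot}
Let $v$ be an $o(1)$-inclusion of an $\eps$-$C^*$ algebra $\A$ into a von Neumann algebra $\B$, with a retraction satisfying $\Gamma(XY)\approx\Gamma(X)\Gamma(Y)$. Then there is a closed ideal $\J\subset\B$ such that the induced map $\A\to\B/\J$ is bijective and preserves the norm up to a factor $1+o(1)$. If $\A$ is almost dual and $\Gamma$ is weak$^*$ continuous, then $\J$ is weak$^*$ closed.
\end{Lemma}

\begin{proof}
Call a projection $p\in\B$ small if $\|\Gamma(p)\|<1/2$. In that case, $\|\Gamma(p)\|=o(1)$. Hence smallness passes to subprojections, equivalent projections, and sums of two orthogonal projections. It passes to $p\vee q$ because $p\vee q-p$ is equivalent to a subprojection of $q$. Therefore, the elements whose right support is small form a two-sided ideal. Let $\J$ be its closure. We have $\|\Gamma|_\J\|=o(1)$, so $\|X\|=\|\Gamma v(X)\|\le\|v(X)+\J\|+o(1)\|X\|$.

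Suppose that $\Gamma(Y)=0$ and $\|Y\|=1$. The spectral projection of $|Y|$ for $[\frac14,1]$ has the form $ZY$ with $\|Z\|\le4$, so it is small and $\|Y+\J\|\le\frac14$. Applying this to multiples of $Y-v\Gamma(Y)$, we see that the unit ball of $\B/\J$ is within $\frac12+o(1)$ of the closed image of $\A$. Surjectivity follows. Under the last hypothesis, the supremum $z$ of all small projections is small, and so $\J=\B z$.
\end{proof}

\begin{Corollary}\label{cor_sakai}
An almost dual $C^*$ algebra is a von Neumann algebra.
\end{Corollary}

\begin{proof}
Apply the lemma to $\A\subseteq\A^{**}$, using \eqref{Gamma_mult}. The map $\A\to\A^{**}/\J$ is a $*$-isomorphism onto a von Neumann algebra.
\end{proof}

\begin{Lemma}\label{lem_assoc}
An exactly associative $\eps$-$C^*$ algebra has an exact unit $O(\eps)$-close to $I$ and a $C^*$ norm within a factor $1+O(\eps)$ of the given norm.
\end{Lemma}

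\begin{proof}
The element $J=\La_I^{-1}(I)=I+O(\eps)$ satisfies $I(JX)=IX$, so it is a left unit. A right unit is obtained likewise, and the two coincide. For Hermitian $H$, axiom \eqref{ax3} bounds $e^{itH}$ uniformly in real $t$, so $H$ has real spectrum. By Pt\'ak's theorem \cite[\S41]{BD}, in a Banach $*$-algebra with this property, $r(X^\dag X)^{1/2}$ is a $C^*$ seminorm, where $r$ is the spectral radius. Repeated squaring gives $(1-\eps)\|H\|\le r(H)\le(1+\eps)\|H\|$, which yields the comparison of norms.
\end{proof}

\section{Folding a matrix into a column}\label{sec_fold}

The entries of a matrix $D$ over a $C^*$ algebra generate an ideal, and this ideal has an approximate unit. We need a version of this fact that is uniform in the size of $D$. In an extended algebra, the axioms apply to rectangular matrices after padding with zeros.

\begin{Lemma}[Folding]\label{lem_fold}
Let $\A$ be an extended $\eps$-$C^*$ algebra, $D\in\Ma{k,n}(\A)$, and $\|D\|\le1$. Then there exist $m$ and a column $W\in\Ma{mn,1}(\A)$ such that $E=D^{(m)}W$ satisfies
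\begin{equation}\label{fold}
\|W\|\le11,\qquad \|E\|\le2,\qquad \bigl\|D-D\,(E^\dag E)^{(n)}\bigr\|\le\tfrac18.
\end{equation}
\end{Lemma}

\begin{proof}
It suffices to consider $n$ that are powers of two. Suppose that the lemma fails for algebras $\A_j$ with $\eps_j\to0$. Let $n_j$ be the least power of two for which it fails in $\A_j$, and let $D_j$ be a counterexample. We pass to the ultraproduct, where a \emph{size} is a sequence of positive integers and $\mathfrak M_{k,l}$ is the ultraproduct of the spaces $\Ma{k_j,l_j}(\A_j)$. Any finitely many of these spaces are corners of one $C^*$ algebra. Put $n=(n_j)$, $D=(D_j)$, and $G=(|D|-\frac1{10})_+\in\mathfrak M_{n,n}$.

For each size $l$, let $\W_l$ consist of the matrices $G^{(m)}X$, where $m$ is any size and $X\in\mathfrak M_{mn,l}$. These sets are closed under vertical stacking. Jointly, they are also closed under $Y\mapsto Y^{(m)}$ and right multiplication by matrices. So $\{Y^\dag Y:Y\in\W_l\}$ is a convex cone invariant under unitary conjugation. As $c$ runs over this cone, $c(1+c)^{-1}$ increases to a central projection $p_l\in\mathfrak M_{l,l}^{**}$, namely the supremum of the supports of all $c$. We claim that
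\begin{equation}\label{Gp}
G=G\,p_1^{(n)},
\end{equation}
where the map $X\mapsto X^{(n)}$ has been extended to biduals.

If $n=1$, the claim holds because $G\in\W_1$. Otherwise, we may assume that $n=2l$. By minimality, \eqref{fold} can be achieved for all contractions with $l$ columns. Apply it to $D'=Y(1+Y^\dag Y)^{-1/2}$, where $Y\in\W_l$. The resulting column $E'$ lies in $\W_1$, so $E'=E'p_1$ and $\|D'(1-p_1^{(l)})\|\le\frac18$. Taking the limit over the cone, we get $\|p_l(1-p_1^{(l)})\|\le\frac18$. These projections commute, and hence $p_l\le p_1^{(l)}$. The left and right halves of $G$ belong to $\W_l$, which proves \eqref{Gp}.

By \eqref{Gp} and Dini's theorem on the state space, there is $Y=G^{(m)}X\in\W_1$ such that $c=Y^\dag Y$ and $e=c(1+c)^{-1}$ satisfy $\|G(1-e^{(n)})G\|\le10^{-4}$. The definition of $G$ implies that $c'=100\,Y^\dag(D^\dag D)^{(m)}Y\ge c$. Set $W=10\,Y(1+c')^{-1/2}$. Then $\|W\|\le10$ and $e\le E^\dag E=c'(1+c')^{-1}\le1$. Consequently,
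\[
\bigl\|D\bigl(1-(E^\dag E)^{(n)}\bigr)\bigr\|\le\tfrac1{10}+\|G(1-e^{(n)})G\|^{1/2}\le0.11.
\]
All inequalities in \eqref{fold} hold strictly. So they hold for some $D_j$, which is a contradiction.
\end{proof}

\section{Averaging over rows}\label{sec_avg}

Throughout this section, $\A$ is an extended $\eps$-$C^*$ algebra and $\Z=\A^{**}$. The operator space structure on $\Z$ is given by $\Ma{k,l}(\Z)=\Ma{k,l}(\A)^{**}$.

\begin{Lemma}\label{lem_bidual}
$\Z$ is an extended $\eps$-$C^*$ algebra with separately weak$^*$ continuous multiplication.
\end{Lemma}

\begin{proof}
For $f\in\A^*$, the sum $\sum_if(X_iY_i)$ is bounded by a constant times the norms of the row $(X_i)$ and the column $(Y_i)$. A bilinear form with this property factors through a Hilbert space \cite[Chapter~17]{Pau}, so it has a separately weak$^*$ continuous extension to $\Z$. Thus, the Arens product is separately continuous, and all axioms except \eqref{ax3} follow by taking limits.

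Let $f\in\Ma{n}(\A)^*$ have norm one. Axiom \eqref{ax3} for a block column gives $(1-\eps)\sum_i|f(X_i)|^2\le\|\sum_iX_i^\dag X_i\|$. Apply the Hahn--Banach theorem to the convex set of sums $\sum_iX_i^\dag X_i$ with $\sum_i|f(X_i)|^2=1$. We obtain a Hermitian functional $\rho$ of norm at most one such that the form $\rho(X^\dag Y)-(1-\eps)\overline{f(X)}f(Y)$ is positive semidefinite. This form equals $\langle TX,TY\rangle$ for some bounded map $T$ into a Hilbert space. On the bidual, it equals $\langle T^{**}X,T^{**}Y\rangle$ and remains positive. Since $f$ is arbitrary, \eqref{ax3} follows.
\end{proof}

An $n\times n$ matrix $\ph$ of linear maps on $\Z$ acts on matrices with $n$ rows by the rule $[\ph(X)]_{il}=\sum_k\ph_{ik}([X]_{kl})$. On matrices with $mn$ rows, it acts on each group of $n$ rows separately. Let $\|\ph\|$ be the supremum of the norms of all these actions, and let $\C_n$ be the space of $\ph$ with $\|\ph\|<\infty$. For example, $\La_B\in\C_n$ for $B\in\Ma{n}(\Z)$. Our goal is the following approximate form of the Christensen--Sinclair projection.

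\begin{Proposition}\label{prop_E}
Fix a sufficiently small $\theta>0$. If $\eps$ is small enough in terms of $\theta$, there is a linear map $\EE\colon\C_1\to\Z$ whose entrywise extensions $\C_n\to\Ma{n}(\Z)$ have norm at most $2$ and satisfy
\begin{equation}\label{E_prop}
\EE(\La_B)=B+O(\theta),\qquad \EE(\La_B\ph)=B\,\EE(\ph)+O(\theta),\qquad \EE(\ph\La_B)=\EE(\ph)B+O(\theta)
\end{equation}
for all $n$ and all $\ph\in\C_n$, $B\in\Ma{n}(\Z)$ of norm at most one.
\end{Proposition}

Call a finite row $a$ over $\Z$ \emph{admissible} if $\|aa^\dag-I\|\le\theta$. Write $I_n=I^{(n)}$, and for $\ph\in\C_n$ define
\[
\Pi\ph=\La_{\ph(I_n)},\qquad \ph_a(X)=\ph\bigl(Xa^{(l)}\bigr)\,(a^{(l)})^\dag\quad\text{for $X$ with $l$ columns}.
\]
The entries of $\ph_a$ are the maps $X\mapsto\sum_s\ph_{ik}(Xa_s)a_s^\dag$. For admissible $a$ and $b$, there is an admissible $c$, independent of $\ph$, such that
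\begin{equation}\label{rows}
\|\ph_a\|\le(1+O(\theta))\|\ph\|,\quad \|(\La_B)_a-\La_B\|\le O(\theta)\|B\|,\quad \|(\ph_a)_b-\ph_c\|\le O(\theta)\|\ph\|.
\end{equation}
Indeed, let $c'$ be the row of all products $b_ra_s$, and put $c=c'+\frac12(I-c'c'^\dag)c'$. Then $c=c'+O(\theta)$ and $\|cc^\dag-I\|\le O(\theta^2+\eps)\le\theta$. Each estimate in \eqref{rows} involves only a bounded number of matrix products.

A \emph{test} is a functional on $\C_n$ of the form $t(\ph)=f(\ph(X))$, where $X\in\Ma{mn,l}(\Z)$ and $f\in\Ma{mn,l}(\A)^*$. Let $\|t\|$ be the infimum of $\|f\|\|X\|$ over such representations. Taking direct sums of the matrices $X$ shows that the tests form a normed space. Its dual is $\C_n$. Indeed, a functional of norm at most one is bilinear in $(f,X)$ for $m=l=1$, so it defines a map $\ph$ on $\Ma{n,1}(\Z)$. By linearity, it equals $t\mapsto t(\ph)$ on all tests, and therefore $\|\ph\|\le1$. In particular, $\|t\|=\sup_{\|\ph\|\le1}|t(\ph)|$. By Lemma~\ref{lem_bidual}, both $t\Pi$ and $t^a\colon\ph\mapsto t(\ph_a)$ are again tests.

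\begin{Lemma}\label{lem_gain}
If $\|t\Pi\|\le\|t\|/4$, then $\|t^a\|\le(1-\kappa)\|t\|$ for some admissible $a$, where $\kappa=10^{-6}$.
\end{Lemma}

\begin{proof}
Suppose the contrary, with $\|t\|=1$. The set of all $t^a$ is convex because admissible rows can be concatenated with weights $\sqrt\lambda$ and $\sqrt{1-\lambda}$. Hence there is $\ph$ with $\|\ph\|\le1$ such that
\begin{equation}\label{extremal}
\operatorname{Re}t(\ph_a)\ge1-\kappa\qquad\text{for all admissible }a.
\end{equation}
Represent $t$ by an $N\times l$ matrix $X$ and a functional $f$ with $\|X\|\le1$ and $\|f\|\le1+\theta$. The matrix $D=\frac13\bigl(\ph(X)-\ph(I_N)X\bigr)$ is a contraction. The hypothesis and \eqref{extremal} for $a=I$ give $\operatorname{Re}f(D)\ge\frac15$.

Let $W$ and $E=D^{(q)}W$ be supplied by Lemma~\ref{lem_fold}. Define
\[
Y=\frac1{20}\begin{pmatrix}W\\ X^{(q)}W\end{pmatrix},\qquad
a=\begin{pmatrix}Y^\dag&(I-Y^\dag Y)^{1/2}\end{pmatrix},\qquad
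R=\frac12\begin{pmatrix}X^{(q)}&-I_{qN}&0\end{pmatrix}.
\]
Since $\|Y\|\le0.8$, the row $a$ is admissible. Furthermore, $\|R\|\le1$, $Ra^\dag\approx0$, and $\ph(R)a^\dag\approx\frac3{40}E$. Let $T$ be the matrix obtained by placing $Xa^{(l)}$ above $R^{(l)}$. The off-diagonal blocks of $TT^\dag$ are $o(1)$, so $\|T\|\le1+O(\theta)$. Therefore,
\[
\ph(T)\,(a^{(l)})^\dag\approx\begin{pmatrix}\ph_a(X)\\ \frac3{40}E^{(l)}\end{pmatrix}
\]
has norm at most $1+O(\theta)$. Multiply it on the left by $\bigl(I_N\ \ \ sD(E^\dag)^{(l)}\bigr)$, where $s=10^{-3}$. The latter matrix has norm at most $1+2s^2+O(\eps)$. Applying $f$ and using \eqref{fold} and \eqref{extremal}, we get
\[
1-\kappa+\tfrac3{40}\,s\,\bigl(\tfrac15-\tfrac18\bigr)\le1+2s^2+O(\theta).
\]
This is false when $\theta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_E}]
Write $t'=t-t\Pi$. For $\|t\|\le1$, we have $\|t'\|\le3$ and $\|t'\Pi\|\le O(\eps)$. It follows from \eqref{rows} that every $u=(t')^a$ satisfies
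\begin{equation}\label{uPi}
\|u\|\le4,\qquad \|u-u'\|=\|u\Pi\|\le O(\theta).
\end{equation}
Consider the numbers
\[
\alpha_N=\sup_{\|t_1\|,\dots,\|t_N\|\le1}\ \inf_a\ \max_i\|(t_i')^a\|.
\]
Starting from $t'$, we can apply Lemma~\ref{lem_gain} until the norm falls below $1/200$. The number of steps is bounded by a universal constant, so \eqref{rows} combines them into one with error $O(\theta)$. Thus, $\alpha_1\le1/100$.

Given $N+1$ tests, choose one row for the first $N$ of them, and then another for what has become of the last test. Given $N$ tests, choose one row for all of them, and then another for the $N$ resulting tests, rescaled to the unit ball. By \eqref{rows} and \eqref{uPi}, these two procedures show that
\[
\alpha_{N+1}\le\max\{\alpha_N,4\alpha_1\}+O(\theta),\qquad \alpha_N\le\alpha_N^2+O(\theta).
\]
If $\alpha_N\le\frac12$, the second inequality gives $\alpha_N\le O(\theta)$, and then the first gives $\alpha_{N+1}\le\frac12$. Hence $\alpha_N\le O(\theta)$ uniformly in $N$ and $n$.

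Tests for different $n$ can be brought to a common $n$ by padding. So for each finite family of tests of norm at most one, some admissible $a$ satisfies $|t(\ph_a-\Pi\ph_a)|\le O(\theta)\|\ph\|$ for all $t$ in the family and all $\ph$. Let $\bar\ph(X)$ be the weak$^*$ limit of $\ph_a(X)$ along a cofinal ultrafilter on the set of families. Then $\|\bar\ph-\Pi\bar\ph\|\le O(\theta)\|\ph\|$. Put $\EE(\ph)=\bar\ph(I_n)$. The norm bound and the first two equations in \eqref{E_prop} hold for each admissible row and pass to the limit. As for the third, $\EE(\ph\La_B)=\bar\ph(B)+O(\eps)=\bar\ph(I_n)B+O(\theta)$.
\end{proof}

\section{Proof of the theorem on extended algebras}\label{sec_ext}

For any bilinear multiplication, the defect $h(X,Y,Z)=(XY)Z-X(YZ)$ obeys the identity
\begin{equation}\label{pentagon}
Xh(Y,Z,W)-h(XY,Z,W)+h(X,YZ,W)-h(X,Y,ZW)+h(X,Y,Z)W=0.
\end{equation}
Adding a bilinear map $g$ to the multiplication changes $h$ to $h-\partial g+O(\|g\|^2)$, where
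\[
\partial g(X,Y,Z)=Xg(Y,Z)-g(XY,Z)+g(X,YZ)-g(X,Y)Z.
\]
Suppose that the multiplication is compatible with the involution. Replacing $g(X,Y)$ with $g(Y^\dag,X^\dag)^\dag$ then preserves both $\|g\|$ and $\|h-\partial g\|$. By taking the mean of the two maps, we can and always will keep the new multiplication compatible.

\begin{proof}[Proof of Theorem~\ref{th_ext}]
In this proof, norms of multilinear maps are suprema over all matrix levels. Construct $\EE$ once, for the original multiplication on $\Z=\A^{**}$. Consider any compatible multiplication within $\theta$ of the original one. Equations \eqref{E_prop} remain valid for it. Let $h$ be its associativity defect, and suppose that $\|h\|\le\eta\le\eps$.

For $X,Y\in\Ma{n}(\Z)$, the map $h(X,Y,\cdot\,)$ belongs to $\C_n$ and has norm at most $\eta\|X\|\|Y\|$. Since $\EE$ acts entrywise,
\[
g(X,Y)=-\EE\bigl(h(X,Y,\cdot\,)\bigr)
\]
is the matrix extension of a single bilinear map on $\Z$, and $\|g\|\le2\eta$. Regard \eqref{pentagon} as an identity between linear maps of $W$ and apply $\EE$. By \eqref{E_prop}, the result is $\|h-\partial g\|\le O(\theta)\eta$. The corrected multiplication therefore has defect $O(\theta+\eta)\eta$, which is at most $\eta/2$ for a suitable universal $\theta$.

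We iterate this step, starting with $\eta=\eps$. The total change is at most $4\eps\le\theta$, so the process can be continued and converges to an associative multiplication. By Lemma~\ref{lem_assoc}, applied at each matrix level, the identity map is an extended $O(\eps)$-isomorphism of $\Z$ onto a $C^*$ algebra $\B$. By Corollary~\ref{cor_sakai}, $\B$ is a von Neumann algebra.

Now let $\A$ be a dual space. In view of \eqref{Gamma_mult}, Lemma~\ref{lem_quot} applies to the inclusion $\A\to\B$. The resulting map $\A\to\B/\J$ is a bijective extended $O(\eps)$-homomorphism, and it is bounded below by $1-o(1)$. By (K1), it is an extended $O(\eps)$-isomorphism. Finally, $\B/\J$ is almost dual, and hence a von Neumann algebra.
\end{proof}

\section{Matrix coordinates}\label{sec_mat}

From now on, algebras are not assumed to be extended. A \emph{matrix system} of size $n$ and accuracy $\delta$ is a non-unital $\delta$-homomorphism $v\colon\Ma{n}\to\B$ with $v(e_{11})$ nonvanishing. It is bounded below because $\|\alpha\|e_{11}=\beta\alpha\beta'$ for suitable contractions $\beta,\beta'$. So by (K1), it almost preserves the norm. The following use of averaging over a matrix subalgebra is standard in the cohomology of operator algebras~\cite{CES,SS}.

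\begin{Lemma}\label{lem_coord}
Let $v$ be a matrix system of size $n$ and accuracy $\eps$ in an $\eps$-$C^*$ algebra. Then there are a space $\B_0$ with a multiplication, an involution, and a unit, a norm that makes $\Ma{n}(\B_0)$ into an $O(\eps)$-$C^*$ algebra, and an $O(\eps)$-isomorphism $w\colon\Ma{n}(\B_0)\to\Su_{v(I)}$ with $w(\alpha\otimes I)=v(\alpha)+O(\eps)\|\alpha\|$. The norm satisfies
\begin{equation}\label{almost_Ruan}
\|\alpha X\beta\|\le\|\alpha\|\|X\|\|\beta\|,\qquad \|X_1\oplus\dots\oplus X_r\|\le(1+O(\eps))\max_i\|X_i\|,
\end{equation}
where matrices of size less than $n$ are padded with zeros.
\end{Lemma}

\begin{proof}
After compression, we may assume that $v$ is a unital $O(\eps)$-homomorphism into $\B=\Su_{v(I)}$. The map
\[
\rho(\alpha\otimes\beta)=\tfrac12\bigl(\La_{v(\alpha)}\Ra_{v(\beta)}+\Ra_{v(\beta)}\La_{v(\alpha)}\bigr)
\]
from the projective tensor product $\Ma{n}\hat\otimes\Ma{n}^{\mathrm{op}}$ to the Banach algebra $\Bo(\B)$ is unital and multiplicative up to $O(\eps)$. We use Johnson's iteration (\cite[Theorem~3.1]{Joh88}; see also the proof of \cite[Lemma~8.2]{Kit}),
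\[
\rho(x)\ \mapsto\ \rho(x)+\int\rho(g^{-1})\bigl(\rho(gx)-\rho(g)\rho(x)\bigr)\,dg,
\]
where $g=u\otimes u'$ with independent Haar unitaries $u,u'$. Each step turns a defect $\delta$ into $O(\delta^2)$, so the limit is an exact unital homomorphism $O(\eps)$-close to $\rho$. The iteration respects the symmetry given by $\alpha\otimes\beta\mapsto\beta^\dag\otimes\alpha^\dag$ and the involution of $\B$. Thus, $\B$ becomes an $\Ma{n}$-bimodule with $(\alpha X\beta)^\dag=\beta^\dag X^\dag\alpha^\dag$.

Define a new norm, unit, and multiplication by the expressions
\[
\sup_{\|\alpha\|,\|\beta\|\le1}\|\alpha X\beta\|,\qquad \int uIu^\dag\,du,\qquad
\int u_1^\dag\bigl((u_1Xu_2)(u_2^\dag Yu_3)\bigr)u_3^\dag\,du_1\,du_2\,du_3.
\]
All three are $O(\eps)$-close to the old ones. The new unit commutes with $\Ma{n}$. The new product $\circ$ is compatible with the involution and satisfies $(\alpha X\beta)\circ(Y\gamma)=\alpha\bigl(X\circ(\beta Y)\bigr)\gamma$, first for unitary $\alpha,\beta,\gamma$ and then for all by linearity. So with $\B_0=e_{11}\B e_{11}$, the bijection $w(e_{ij}\otimes X)=e_{i1}Xe_{1j}$ carries the matrix product to $\circ$. Transport the new norm along $w$.

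The first inequality in \eqref{almost_Ruan} holds by construction. The corners $\Ma{k}(\B_0)$ are $O(\eps)$-$C^*$ algebras, as are their direct sums with the maximum norm. The second inequality is (K1) for the block-diagonal embedding of such a sum.
\end{proof}

\begin{Corollary}[Doubling]\label{cor_double}
Let $v$ and $v'$ be matrix systems of sizes $n$ and $2$ and accuracy $\delta\ge\eps$ in an $\eps$-$C^*$ algebra, with $\|v(e_{11})v'(I)-v'(I)\|\le\delta$. Then there is a matrix system $v''$ of size $2n$ and accuracy $c_0\eps$ such that $v''(e_{11})=v'(e_{11})+O(\delta)$.
\end{Corollary}

\begin{proof}
Apply the lemma with $\delta$ in place of $\eps$. The map $v'$ is $O(\delta)$-close to $w(e_{11}\otimes u(\cdot))$ for a non-unital $O(\delta)$-homomorphism $u\colon\Ma{2}\to\B_0$. By \eqref{almost_Ruan}, $\|\alpha\otimes X\|\le2\|\alpha\|\|X\|$. Expanding in the four matrix units of $\Ma{2}$, we find that $w\circ(1\otimes u)$ is a matrix system on $\Ma{n}\otimes\Ma{2}$ of accuracy $O(\delta)$. It remains to apply (K2).
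\end{proof}

\begin{Corollary}\label{cor_limit}
Let $v_j$ be matrix systems of accuracy $O(\eps)$ in $\eps$-$C^*$ algebras $\B_j$, with sizes tending to infinity. Let $P=(v_j(e_{11}))$ in the ultraproduct of the $\B_j$ along a free ultrafilter. Then $\Su_P$ is $O(\eps)$-isomorphic to an extended $O(\eps)$-$C^*$ algebra.
\end{Corollary}

\begin{proof}
The algebra $\Su_P$ is $O(\eps)$-isomorphic to the ultraproduct $\C$ of the algebras $\B_0$ given by the lemma. Every $\Ma{k}(\C)$ is an $O(\eps)$-$C^*$ algebra, and \eqref{almost_Ruan} holds for all sizes. Let $\|X\|'$ be the infimum of $\max_i\|Y_i\|$ over representations $X=\alpha(Y_1\oplus\dots\oplus Y_r)\beta$ with scalar contractions $\alpha,\beta$. This function satisfies both operator space axioms exactly, and they imply the triangle inequality. It is preserved by the involution, and by \eqref{almost_Ruan}, it is within a factor $1+O(\eps)$ of $\|X\|$.
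\end{proof}

\section{The existence of one-dimensional projections}\label{sec_proj}

Fix an $\eps$-$C^*$ algebra $\A$. In this section, its enlargements carry the symmetrized product, so they are $\eps'$-$C^*$ algebras for a common $\eps'=o(1)$. The word ``projection'' means a nonvanishing $O(\eps')$-projection. Whenever a small $\delta$ is fixed, we assume $\eps$ to be small in terms of $\delta$.

\begin{Lemma}\label{lem_nested}
Let $X_1,X_2,\ldots$ belong to an enlargement $\B$. Suppose that $\frac12\le\|X_j\|\le6$, $X_j^\dag=X_j+O(\delta)$, and $X_iX_j=X_j+O(\delta)$ for $i<j$. Then their weak$^*$ limit $X\in\B^{**}$ along a free ultrafilter is $O(\delta)$-close to a projection, and $X_iX=X+O(\delta)$.
\end{Lemma}

\begin{proof}
Taking the limit in $j$ and then in $i$ gives $X_iX=X+O(\delta)$ and $X^2=X+O(\delta)$. Choose norm one functionals with $f_j(X_j)=\|X_j\|$, and put $f(Y)=\lim_jf_j(YX_j)$. Then $\|f\|\le7$ and $|f(X)|\ge\frac12-O(\delta)$, so $X$ is nonvanishing. Apply (K2) to its Hermitian part.
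\end{proof}

\begin{Lemma}\label{lem_eigen}
Let $\B$ be an enlargement, $Y\in\B$, and $\|Y\|=1$. Then some enlargement containing $\B$ has a projection $Q$ with $Y^\dag YQ\approx Q$.
\end{Lemma}

\begin{proof}
It suffices to achieve accuracy $O(\delta)$ for each small fixed $\delta$. Put $S_Y=(I-Y^\dag Y)^{1/2}$. An \emph{$N$-sequence for $Y$} is a family $(U_k)_{|k|\le N}$ in $\B$ such that $\|U_k\|\le2$, $\|U_1-I\|\ge1$, and all of the elements
\[
U_0-I,\qquad U_k^\dag-U_{-k},\qquad U_kU_l-U_{k+l},\qquad (U_k-I)S_Y
\]
that are defined have norm at most $\delta$.\medskip

\noindent\textbf{Stage 1: long sequences.} We construct $N$-sequences for $N=1,2,4,\ldots$, for all $Y$ of norm one at once. Let $g\colon[0,1]\to[0,1]$ be continuous, with $g=0$ on $[0,1-\delta^4]$ and $g(1)=1$. Let $Z$ be $g(Y^\dag Y)$, normalized to have norm one. By transfer, $\|ZS_Y\|\le\delta^2+o(1)$, and $U_k=e^{i\pi kZ}$ is a $1$-sequence for $Y$.

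For the inductive step, take an $N$-sequence for $Z$. Change $U_0,\dots,U_N$ by $O(\delta)$ so that they become unitary up to $o(1)$. Put $V=U_N$, and let $V^{-1}$ mean $V^\dag$. For $|k|\le4N$ and $0\le r<N$, define
\[
W(k,r)=U_{r'}V^qU_r^\dag,\qquad\text{where}\quad k+r=qN+r',\quad 0\le r'<N.
\]
Here $|q|\le4$. With the second argument taken modulo $N$, we have
\[
W(k,r+l)\,W(l,r)\approx W(k+l,r),\qquad W(k,r)^\dag\approx W(-k,r+k),\qquad W(0,r)\approx I.
\]
Both $U_rU_{N-r}$ and $U_{N-r}U_r$ equal $V+O(\delta)$, so $U_r$ commutes with $V$ up to $O(\delta)$. Write $k=q_0N+r_0$ with $0\le r_0<N$. Up to $O(\delta)$, the element $U_{r'}$ equals $U_{r_0}U_r$ if $q=q_0$, and $U_{r_0}U_rV^\dag$ if $q=q_0+1$. In both cases, $W(k,r)=U_{r_0}V^{q_0}+O(\delta)$.

Let $W_k$ be the mean of $W(k,r)$ over $r$; this is a variant of Kazhdan's averaging~\cite{Kaz}. Then $W_0\approx I$, $W_k^\dag\approx W_{-k}$, and
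\[
W_{k+l}-W_kW_l\approx\frac1N\sum_r\bigl(W(k,r+l)-W_k\bigr)\bigl(W(l,r)-W_l\bigr)=O(\delta^2).
\]
Moreover, $(W_k-I)S_Z$ and $S_Z(W_k-I)$ are $O(\delta)$. Now put $U'_k=I+Z(W_k-I)Z$. Then $(U'_k-I)S_Y=O(\delta^2)$, and
\[
U'_kU'_l-U'_{k+l}\approx Z\bigl(W_kW_l-W_{k+l}-(W_k-I)S_Z^2(W_l-I)\bigr)Z=O(\delta^2).
\]
Since $I-Z\approx S_Z^2(I+Z)^{-1}$, we also have $U'_k=W_k+O(\delta)$. In particular, $\|U'_1-I\|\ge1-O(\delta)$. If this norm is less than $1$, then $\|U'_2-I\|\ge1$, because $0.9\le|z-1|\le1.1$ implies $|z^2-1|>1.5$ on the unit circle. Thus, $(U'_k)$ or $(U'_{2k})$ is a $2N$-sequence for $Y$.\medskip

\noindent\textbf{Stage 2: a spectral projection.} In an ultrapower of $\B$, we obtain $U_k$ for all $k\in\mathbb Z$. For a $2\pi$-periodic function $f(x)=\sum_kf_ke^{ikx}$ with $\|f\|_1=\sum_k|f_k|<\infty$, put $U[f]=\sum_kf_kU_k$. Then
\begin{equation}\label{wiener}
\|U[f]\,U[f']-U[ff']\|\le\delta\|f\|_1\|f'\|_1,\qquad \|(U[f]-f(0)I)S_Y\|\le\delta\|f\|_1,
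\end{equation}
and $U[f]$ is Hermitian up to $\delta\|f\|_1$ if $f$ is real. The triangular function $T_{t,h}$ of height one, center $t$, and half-width $h$ has $\|T_{t,h}\|_1=1$. The trapezoid $R_{t,h}=2T_{t,2h}-T_{t,h}$ equals $1$ within distance $h$ of $t$ and vanishes beyond distance $2h$.

Let $h_0=1/100$. If $\delta$ and $\eps$ are small, then $\|U[R_{t_0,h_0}]\|\ge\frac12$ for some $t_0\in[1,2\pi-1]$. Indeed, in an ultraproduct with $\delta,\eps\to0$, the map $f\mapsto U[f]$ is the function calculus of a unitary at distance at least $1$ from $I$.

Suppose that $\|U[R_{t,h}]\|\ge\frac12$. The function $R_{t,h}$ is a combination of seven triangles $T_{t',h/2}$ with $|t'-t|\le3h/2$ and coefficients in $[0,1]$. For one of them, $\|U[T_{t',h/2}]\|\ge\frac1{14}$. As $R_{t',h/2}T_{t',h/2}=T_{t',h/2}$, inequality \eqref{wiener} gives $\|U[R_{t',h/2}]\|\ge1-O(\delta)\ge\frac12$.

Iterating, we get $h_j=2^{-j}h_0$ and centers $t_j\to t$ with $|t_j-t|\le3h_j$. The functions $F_j=R_{t,5h_j}$ satisfy $F_jR_{t_j,h_j}=R_{t_j,h_j}$, so $\|U[F_j]\|\ge\frac12$. Furthermore, $F_iF_j=F_j$ for $i<j$, and $F_j(0)=0$. Lemma~\ref{lem_nested} applied to $U[F_j]$ gives a projection $Q$. By \eqref{wiener}, $QS_Y=O(\delta)$, and hence $Y^\dag YQ=Q+O(\delta)$.
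\end{proof}

\begin{Proposition}\label{prop_atom}
For each $X\in\A$ of norm one, some enlargement contains a one-dimensional projection $Q$ with $\|XQ\|\ge3/4$.
\end{Proposition}

\begin{proof}
Fix a small $\delta$, and use Lemma~\ref{lem_eigen} to find a projection $P_0$ with $X^\dag XP_0\approx P_0$. We will construct a projection $Q$ in an enlargement $\B$ such that
\begin{equation}\label{minimal}
P_0Q=Q+O(\delta),\qquad \operatorname{dist}(QYQ,\CC Q)\le O(\delta)\|Y\|\quad(Y\in\B).
\end{equation}
The first property gives $\|XQ\|\ge3/4$. By the second, the unit ball of $\Su_Q$ is close to a line in $\Su_Q$, so $\dim\Su_Q=1$ by Riesz's lemma.

Call a projection $P$ in an enlargement \emph{abelian} if $\Su_P$ is $\delta$-commutative in every further enlargement. Suppose that $P$ is not abelian. Every noncommutative $C^*$ algebra contains a nonzero element of square zero. So by transfer, some further enlargement contains $Y\approx PYP$ with $\|Y\|=1$ and $Y^2\approx0$. Let $Q'$ be given by Lemma~\ref{lem_eigen} for this $Y$. The assignments $e_{11}\mapsto Q'$, $e_{21}\mapsto YQ'$, $e_{22}\mapsto(YQ')(YQ')^\dag$ define a matrix system $v'$ of size two and accuracy $o(1)$, with $Pv'(I)\approx v'(I)$.

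Start with the matrix system of size one given by the unit of $\Su_{P_0}$. As long as $v(e_{11})$ is not abelian, enlarge the algebra and double $v$ by Corollary~\ref{cor_double}. We apply that corollary inside $\Su_{P_0}$, so all the systems lie in $\Su_{P_0}$ and have the same accuracy $O(\eps')$.\medskip

\noindent\textbf{Case 1: the process does not stop.} Let $\B'$ be the ultraproduct of the enlargements used. Corollary~\ref{cor_limit} gives a projection $P\in\Su_{P_0}$, an extended $o(1)$-$C^*$ algebra $\C$, and a non-unital $o(1)$-inclusion $u\colon\C\to\B'$ with $u(I)\approx P$. Moreover, for each $Y$ in the unit ball, $PYP\approx u(Z)$ for some $Z$ with $\|Z\|\le2$. By Goldstine's theorem and weak$^*$ compactness, all these properties of $u$ pass to $u^{**}$.

By Theorem~\ref{th_ext}, $\C^{**}$ is $o(1)$-isomorphic to a $C^*$ algebra $\N$. Taking biduals once more, we get a map $\tilde u$ with the same properties from $\N^{**}$ to the fourth dual $\B$ of $\B'$. The support $q\in\N^{**}$ of a pure state of $\N$ satisfies $q\N^{**}q=\CC q$. Hence a projection close to $\tilde u(q)$ satisfies \eqref{minimal}.\medskip

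\noindent\textbf{Case 2: we reach an abelian projection $P_1\in\Su_{P_0}$.} We now work with projections lying in $\Su_{P_1}$, using compression and (K2) to keep them there with a fixed accuracy. For two such projections, $P'-PP'$ is idempotent up to $O(\delta)$, so its norm is either $O(\delta)$ or at least $\frac12$. Write $P'\preceq P$ in the first case. Due to this dichotomy, the relation $\preceq$ is transitive with no accumulation of errors.

Given $P$ and a Hermitian contraction $H$, apply Lemma~\ref{lem_eigen} to the normalization of $P(H+2I)P$. By transfer, this yields $P'\preceq P$ with $P'HP'\approx\lambda P'$ for some number $\lambda$. Any $P''\preceq P'$ then satisfies $P''HP''=\lambda P''+O(\delta)$. We can treat any finite set of elements $H$ in succession, and then take an ultraproduct over all such finite sets. So if $P_j$ lies in an enlargement $\B_j$, there exist $\B_{j+1}\supseteq\B_j$ and $P_{j+1}\preceq P_j$ such that
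\[
\operatorname{dist}(P_{j+1}YP_{j+1},\CC P_{j+1})\le O(\delta)\|Y\|\qquad(Y\in\B_j).
\]
Let $\B$ be the bidual of the completed union of the $\B_j$, and let $Q$ be obtained from $(P_j)$ by Lemma~\ref{lem_nested}. Then \eqref{minimal} holds for $Y\in\bigcup_j\B_j$. The map $Y\mapsto QYQ$ is $o(1)$-close to $Y\mapsto((YQ)^\dag Q)^\dag$ computed with the first Arens product, and the latter map is weak$^*$ continuous. Therefore, \eqref{minimal} holds on all of $\B$.
\end{proof}

\section{Proof of the representation theorem}\label{sec_GN}

The next lemma refines a construction in \cite[Section~7]{Kit} by keeping track of the associativity defect separately. We return to the unsymmetrized product.

\begin{Lemma}\label{lem_rep}
Let $\A$ be associative with accuracy $\eta\le\eps$, and let $Q$ be a one-dimensional projection in an enlargement $\B$. Then there is an idempotent $C\approx\Ra_Q$ whose image $\Hi_Q$ is a Hilbert space with $\zeta^\dag\xi\approx\langle\zeta,\xi\rangle Q$ and $\langle\xi,\xi\rangle\approx\|\xi\|^2$. There is also an $O(\eps)$-homomorphism $\pi_Q\colon\A\to\Bo(\Hi_Q)$, multiplicative up to $O(\eta)$, such that $\pi_Q(X)\xi\approx X\xi$.
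\end{Lemma}

\begin{proof}
By Lemma~\ref{lem_enl}, $\B$ is associative with accuracy $\eta$. The iteration $Q\mapsto3Q^2-2Q^2Q$ turns an idempotency defect $\delta$ into $O(\delta^2+\eta)$. So there is $Q'\approx Q$ with $\|Q'^2-Q'\|\le O(\eta)$. By (K3), there is an idempotent $C=\Ra_{Q'}+O(\eta)$. It commutes with $\La_X$ up to $O(\eta)\|X\|$. Hence $\pi_0(X)=C\La_X|_{\Hi_Q}$ is multiplicative up to $O(\eta)$, and $\pi_0(I)=1+O(\eps)$.

Choose a functional $\lambda$ with $\lambda(Q)=1$ and $\|\lambda\|\le2$, and put $b(\zeta,\xi)=\lambda(\zeta^\dag\xi)$. Since $Q$ is one-dimensional, $\zeta^\dag\xi\approx b(\zeta,\xi)Q$ for $\zeta,\xi\in\Hi_Q$. By transfer, $b$ is Hermitian up to $o(1)$ on $\Hi_Q$, and $b(\xi,\xi)\approx\|\xi\|^2$. We take the Hermitian part of $b$ as the inner product.

For $X\in\A$, the exact equality $(X\zeta)^\dag=\zeta^\dag X^\dag$ gives $b(X\zeta,\xi)=b(\zeta,X^\dag\xi)+O(\eta)\|X\|\|\zeta\|\|\xi\|$. The same relation follows for the conjugate transpose of $b$. Thus, $\pi_0(X)^\dag=\pi_0(X^\dag)+O(\eta)\|X\|$, and we may set $\pi_Q(X)=\frac12\bigl(\pi_0(X)+\pi_0(X^\dag)^\dag\bigr)$.
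\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_GN}]
For each $X\in\A$ of norm one, choose $Q$ by Proposition~\ref{prop_atom}. Let $\pi$ be the direct sum of the corresponding maps $\pi_Q$. Evaluating on the vector $C(Q)\approx Q$ shows that $\|\pi(X)\|\ge\|X\|/2$ for all $X$. By (K1), $\pi$ is an $O(\eps)$-inclusion.
\end{proof}

\section{Dual algebras without matrix norms}\label{sec_plain}

This section proves Theorem~\ref{th_plain}.

\subsection{Atomic algebras}

A finite-dimensional algebra has no enlargements other than itself, so it is atomic by Proposition~\ref{prop_atom} and (K2). (A small change of $Q$ does not affect $\dim\Su_Q$.)

Let $\A$ be atomic and dual. Choose a maximal family of one-dimensional $c_0\eps$-projections $Q_i$ such that $\Su_{Q_i,Q_j}=0$ for $i\ne j$. Lemma~\ref{lem_rep}, with $\A$ as the enlargement, gives an $O(\eps)$-homomorphism
\[
\pi=\bigoplus_i\pi_{Q_i}\colon\ \A\to\N=\prod_i\Bo(\Hi_{Q_i}).
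\]
Given $X$ of norm one, take a one-dimensional $Q$ with $\|XQ\|\ge\frac12$. By maximality, some $\Su_{Q,Q_i}$ contains an element $\xi$ of norm one. It is $o(1)$-close to $\Hi_{Q_i}$, and $\xi\xi^\dag\approx Q$, so $\|X\xi\|\ge\frac12-o(1)$. By (K1), $\pi$ is an $O(\eps)$-inclusion. It remains to show that $\pi$ is onto.

Let $a_k$ be the supremum of the distances to $\pi(\A)$ from contractions in $\N$ of rank at most $k$. For $\xi,\zeta\in\Hi_{Q_i}$, we have $\pi(\xi\zeta^\dag)\approx\xi\langle\zeta,\cdot\,\rangle$. Thus, $a_1=o(1)$, and the singular value decomposition gives $a_{k+1}\le a_k+a_1$. A contraction $T$ of rank at most $k$ is a product $T_1T_2$ of two such contractions. Write $\pi(X_i)=T_i+R_i$ with $\|R_i\|$ exceeding $a_k$ by an arbitrarily small amount at most. Then
\[
\pi(X_1X_2)=T+T_1R_2+R_1T_2+R_1R_2+O(\eps).
\]
The terms $T_1R_2$ and $R_1T_2$ have rank at most $k$, so $a_k\le3a_k^2+O(\eps)$. By induction, $a_k\le O(\eps)$ uniformly in $k$.

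Every contraction $T\in\N$ is a weak limit of finite rank contractions $T_\mu=\pi(X_\mu)+O(\eps)$. Let $X$ be the weak$^*$ limit of $X_\mu$ along a cofinal ultrafilter. For $\zeta,\xi\in\Hi_{Q_i}$, equation \eqref{almost_cont} gives
\[
\langle\zeta,\pi(X)\xi\rangle Q_i\approx\zeta^\dag X\xi\approx\lim_\mu\zeta^\dag X_\mu\xi\approx\langle\zeta,T\xi\rangle Q_i.
\]
Hence $\|\pi(X)-T\|=o(1)$, and the closed subspace $\pi(\A)$ equals $\N$.

\subsection{Properly infinite and commutative algebras}

\begin{Lemma}\label{lem_retract}
Let $\A$ be an almost dual $\sigma$-$C^*$ algebra, where $\sigma\le\eps$. If $\A$ is properly infinite or $O(\eps)$-commutative, then it has an $O(\sigma)$-inclusion into a $C^*$ algebra that admits a retraction.
\end{Lemma}

\begin{proof}[Proof in the properly infinite case]
By transfer, we may assume that $S_i^\dag S_j\approx\delta_{ij}I$. For $n=1,2,4,\ldots$, we construct a matrix system $v$ of size $n$ and accuracy $O(\sigma)$, together with an element $S$ such that
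\begin{equation}\label{isometry}
S^\dag S=I+O(\sigma),\qquad SS^\dag=v(e_{11})+O(\sigma).
\end{equation}
For $n=1$, take $S=v(1)=I$. Given $v$ and $S$, apply Corollary~\ref{cor_double} with $v'(e_{ij})=(SS_i)(SS_j)^\dag$. Put $P=v''(e_{11})$ and $T=\Co_{P,I}(SS_1)$, so that $T^\dag T\approx I$ and $TT^\dag\approx P$. The iteration $T\mapsto\Co_{P,I}\bigl(T+\frac12T(I-T^\dag T)\bigr)$ turns $\delta=\|T^\dag T-I\|$ into $O(\delta^2+\sigma)$. So we can move $T$ by $o(1)$ within $\Su_{P,I}$ to achieve $T^\dag T=I+O(\sigma)$. Now $P-TT^\dag$ is an $O(\sigma)$-projection of norm $o(1)$, and hence of norm $O(\sigma)$. This proves \eqref{isometry} for $2n$, with constants independent of $n$.

By \eqref{isometry}, the map $X\mapsto\frac12\Co_{P,P}\bigl((SX)S^\dag+S(XS^\dag)\bigr)$, with $P=v(e_{11})$, is an $O(\sigma)$-isomorphism of $\A$ onto $\Su_P$; its approximate inverse is $Y\mapsto S^\dag YS$. By Corollary~\ref{cor_limit}, an ultrapower $\A^\omega$ is therefore $O(\sigma)$-isomorphic to an extended $O(\sigma)$-$C^*$ algebra. By Theorem~\ref{th_ext}, $(\A^\omega)^{**}$ is $O(\sigma)$-isomorphic to a $C^*$ algebra. The retraction is given by the adjoint of the natural map from the predual of $\A$ to $(\A^\omega)^*$.
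\end{proof}

\begin{proof}[Proof in the commutative case]
Let $\pi$ be the $O(\sigma)$-inclusion constructed in Section~\ref{sec_GN}. For $X\in\A$, the bound on $\La_X-\Ra_X$ passes to all enlargements. So for each $Q$ used in $\pi$, the element $XQ\approx QXQ$ is close to a multiple of $Q$. The states given by the normalized vectors $C(Q)$ thus define a contraction $\Gamma_0$ from $\Bo(\Hi)$ to a commutative $C^*$ algebra $C(K)$, such that $\chi=\Gamma_0\pi$ is an $o(1)$-inclusion.

Consider the exact projections of $C(K)$ that lie within a small universal distance of $\chi(\A)$. By (K2), that distance is in fact $o(1)$, so these projections form a Boolean algebra. Let $\C$ be their closed linear span. The real part of its unit ball is the closed convex hull of the symmetries $2p-1$, so the unit ball of $\C$ is $o(1)$-close to $\chi(\A)$. The Boolean algebra is complete. Indeed, if $p_\mu\approx\chi(P_\mu)$ is an increasing net and $P=\lim_\mu P_\mu$, then \eqref{almost_cont} gives $PP_\mu\approx P_\mu$, $P^2\approx P$, and $RP\approx P$ whenever $\chi(R)$ approximates an upper bound. So the spectrum of $\C$ is extremally disconnected. By Gleason's theorem~\cite{Gle}, the surjection of $K$ onto this spectrum has a continuous section, which gives a norm one projection $\Gamma_1\colon C(K)\to\C$.

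We now show that $\chi(H)$ is close to $\C$ for each Hermitian contraction $H$. Fix $\delta$ and a real $t$ with $|t|\le2$. Put $Y_0=f(H)$, where $f$ rises linearly from $0$ to $1$ on $[t,t+\delta]$ and is constant elsewhere. Put $Y_{k+1}=F(Y_k)$, where $F$ is continuous and increasing, $F(x)=(x-\delta)_+$ for $x\le1-2\delta$, and $F(x)=1$ for $x\ge1-\delta$. At each point of $K$, the sequence $\chi(Y_k)$ either stays within $2\delta$ of $1$ or is eventually $o(1)$. By dominated convergence, a weak$^*$ cluster point $Y\in\A^{**}$ has $\chi^{**}(Y)$ within $O(\delta)$ of the indicator of a Borel set. That set contains $\{\chi(H)\ge t+\delta\}$ and misses $\{\chi(H)\le t\}$. Hence, up to $O(\delta)$,
\[
Y^2=Y,\qquad Yf(H-2\delta I)=f(H-2\delta I),\qquad Yf(H+2\delta I)=Y.
\]
By \eqref{Gamma_mult}, the image of $Y$ in $\A$ satisfies the same relations. Thus, $\C$ contains a projection equal to $1$ where $\chi(H)\ge t+3\delta$ and to $0$ where $\chi(H)\le t-2\delta$. Letting $t$ run over multiples of $\delta$, we approximate $\chi(H)$ within $O(\delta)$ by an element of $\C$.

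As $\delta$ is arbitrary, $\Gamma_1\chi\approx\chi$. So $\Gamma_1\chi$ is an almost isometric bijection of $\A$ onto $\C$, and $(\Gamma_1\chi)^{-1}\Gamma_1\Gamma_0$ is a retraction for $\pi$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th_plain}]
Let $\A$ be as in Lemma~\ref{lem_retract}, with the inclusion $v$ and the retraction $\Gamma$. Put $d(X,Y)=v(X)v(Y)-v(XY)$. Since the target of $v$ is associative,
\[
v(h(X,Y,Z))=v(X)d(Y,Z)-d(XY,Z)+d(X,YZ)-d(X,Y)v(Z).
\]
Apply $\Gamma$ and use \eqref{tomiyama}. The map $g=\Gamma d$ satisfies $\|g\|\le O(\sigma)$ and $\|h-\partial g\|\le o(1)\sigma$. As in Section~\ref{sec_ext}, we obtain a multiplication that is $O(\sigma)$-close to the given one and associative with accuracy $\eta=o(1)\sigma$.

The other axioms are improved by Theorem~\ref{th_GN}. Let $\pi$ be the representation it gives for the new multiplication. The norm $\|\pi(X)\|$ is within a factor $1+O(\sigma)$ of $\|X\|$ and satisfies \eqref{ax1} and \eqref{ax3} with accuracy $O(\eta)$. The element $J=\La_I^{-1}(I)=I+O(\sigma)$ satisfies $\pi(I)\pi(J)=\pi(I)+O(\eta)$, so $\pi(J)=1+O(\eta)$. With the Hermitian part of $J$ as the unit, we have an $O(\eta)$-$C^*$ algebra, and hence a $(\sigma/2)$-$C^*$ algebra.

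Now iterate with $\sigma=\eps,\eps/2,\eps/4,\ldots$. The total change in the norm, the multiplication, and the unit is $O(\eps)$. So all intermediate algebras are almost dual, and they remain properly infinite or $O(\eps)$-commutative, respectively. The limit is an almost dual $C^*$ algebra, $O(\eps)$-isomorphic to the original algebra. By Corollary~\ref{cor_sakai}, it is a von Neumann algebra.
\end{proof}

\end{document}
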